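\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\rr}{\mathcal{R}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\arr}{\rightarrow}
\newcommand{\se}{\subseteq}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Cohomology of the Euclidean Dehn complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goncharov's conjecture on the cohomology of the Euclidean Dehn complexes
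is proved in all weights, over algebraically closed fields of
characteristic zero and over the real numbers.
\end{abstract}

\maketitle

\section{Introduction}

To an algebraically closed field $F$ Goncharov attached the scissors
congruence groups $\E_n(F)$ of simplices in the Euclidean space
$F^{2n-1}$ \cite{gon2}. The Dehn invariants make their sum a comodule
over the Hopf algebra $S(F)=\bigoplus_k S_k(F)$ of non-Euclidean
simplices. The weight $n$ part of its cobar complex, placed in degrees
$1,\dots,n$, is the Euclidean Dehn complex $\E^\ast_{(n)}(F)$. He
conjectured that
\[
H^i(\E^\ast_{(n)}(F))\simeq\Omega^{i-1}_{F/\q},\qquad 1\le i\le n,
\]
and that the same holds for the classical groups over $\R$
\cite[Conj. 1.1]{gon2}. The groups on the right make up the weight $n$
part of the relative $K$-theory of the dual numbers over $F$.

For $n=2$ and $F=\R$ this is the theorem of Sydler and Jessen
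\cite{syd,jes}, which was given a homological proof by Dupont and Sah
\cite{d-s}. Goncharov remarks that their work and Cathelineau's
(see \cite{cat}) should also give $n=2$ over algebraically closed fields.
We know of no proof in the literature for any $n\ge3$. Already the
statement about $H^1$ is quoted as open in \cite{mal} and \cite{unv}.

Our main theorem says that if $F$ is algebraically closed of
characteristic zero, or if $F=\R$, then for every $n\ge1$ the sequence
\begin{equation}\label{main}
0\arr\E_n\overset{D}{\arr}\bigoplus_{k<n}F\otimes S_k
\overset{\nabla}{\arr}\bigoplus_{k<n-1}\Omega^1\otimes S_k
\overset{\nabla}{\arr}\cdots\overset{\nabla}{\arr}\Omega^{n-1}\arr0
\end{equation}
is exact. This determines the Euclidean groups in terms of the
non-Euclidean ones, and it implies the conjecture for these fields.
Positive characteristic is not treated.

Sections 2 and 3 concern polytopes modulo translations and the relations
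among prisms. In section 4 we introduce a complex attached to a light cone
and prove that the connected Lorentz group acts trivially on its homology.
The proof rests on the weights of a dilation, as do the ``center kills''
arguments of \cite{dup} and \cite{n-s}. In section 5 we deduce that a unit
interval can be cancelled from real scissors congruences. Section 6
computes the groups after multiplication by a large cube. In section 7 we
pass to algebraically closed fields by covering them with formally real
subfields.

We now fix the notation. Unadorned tensor products of fields and modules of
differentials are over $\q$, and all groups are discrete. Let $F$ be
algebraically closed of characteristic zero, or a Pythagorean subfield of
$\R$, and give $F^d$ the form $\sum x_i^2$. A tuple of points is
\emph{Euclidean} if the form is non-degenerate on the affine hull of every
subtuple. The group $\E_n=\E_n(F)$ is generated by the Euclidean
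$2n$-tuples $x$ in $F^{2n-1}$. The generators are alternating, they vanish
if $x$ lies in a hyperplane, $gx=\det(g)x$ for every isometry $g$, and the
boundary of a Euclidean $(2n+1)$-tuple is zero. The $\q$-vector space $S_k$
is defined in the same way from $2k$-tuples of linear hyperplanes in
$F^{2k}$, and $S_0=\q$. The product in $S$ is the orthogonal sum. The
coproduct $\Delta$ and the coaction send a simplex to the sum of the terms
(face)$\,\otimes\,$(transversal cone); see \cite[Sec. 3]{gon1} and
\cite[Sec. 3]{gon2}. Replacing each face by its volume gives the comodule
map $D$.

Let $d\theta:S_1\arr\Omega^1$ be the differential of the angle. On two
lines of slopes $a,b$ its value is $db/(1+b^2)-da/(1+a^2)$. Its $F$-linear
extension is onto. We put
\[
\nabla(\omega\otimes x)=\sum\omega\wedge d\theta(x')\otimes x'',
\]
where $\sum x'\otimes x''$ is the component of $\Delta x$ in
$S_1\otimes S$. This is a derivation and a map of right comodules. Its
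kernel on $F\otimes S$ is denoted by $B(F)=\bigoplus_kB_k(F)$.

\section{Polytopes modulo translations}

In sections 2--5 vector spaces are real and finite dimensional. Whatever in
sections 2 and 3 does not involve a Lorentzian form holds, with the same
proof, over any subfield of $\R$.

Let $L(V)$ be the complex of oriented polyhedral chains in $V$ modulo
translations, graded by dimension. It is the sum, over the linear subspaces
$U\se V$, of the groups $L[U]$ of chains of dimension $\dim U$ parallel to
$U$. We use square brackets in this way for all complexes graded by
subspaces. The component of $\partial x$ in $L[U]$ is called a
\emph{facet} of $x$ and is written $\partial_Ux$. Minkowski sum defines a
product $\wedge$ satisfying the Leibniz rule, and $L(V)$ is functorial
in $V$.

We use the theorem of Jessen--Thorup and Sah \cite{j-t,sah1} (see also
\cite[Chaps. 3, 4]{dup}) in the following form. One has
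$L=\z\oplus\bigoplus_{r\ge1}L^r$, where $L^r$ is a complex of vector spaces
on which the homothety $\lambda$ acts by $\lambda^r$. The space $L^r[U]$ is
zero if $\dim U<r$ and is $\bigwedge^rU$ if $\dim U=r$. If $\dim U>r$, then
$\partial$ is injective on $L^r[U]$. Thus $x\in L^r[U]$ is determined by
its iterated facets along the flags $U_r\subset U_{r+1}\subset\dots\subset
U$. These are the \emph{Hadwiger invariants}, and they lie in
$\bigwedge^rU_r$. We call $U_r$ a \emph{base} of $x$ if one of them is
non-zero.

For a vector $p\ne0$ and $r\ge2$, multiplication by $p$ identifies
$L^{r-1}(V/p)$ with a subcomplex $R^r_p$ of $L^r(V)$, as the Hadwiger
invariants show. Its elements are the \emph{prisms along $p$}. We put
$R^1_p=\R p$.

\begin{lem}\label{hom}
Let $V=\R w\oplus W$ and let $\pi$ be the projection onto $W$. There is a
map $h:L^r(V)\arr L^r(V)/R^r_w$, natural in $(V,\R w,W)$, with
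$\partial h+h\partial=1-\pi$. It takes $L^r[U]$ into the image of
$L^r[U+\R w]$, and kills it if $w\in U$ or $U\se W$. A base of $hx$ is a
base of $x$, or the projection of one, or contains $w$.
\end{lem}
\begin{proof}
Let $h$ be the straight line homotopy from $\pi$ to the identity.
Translating $x$ changes $hx$ by a prism along $w$, and $h$ commutes with
homotheties. The last assertion follows from
$\partial hx=x-\pi x-h\partial x$ by induction on the degree.
\end{proof}

\begin{dfn}
Let $H$ be Lorentzian, that is, of signature $(d-1,1)$ with $d\ge2$. Let
$M(H)\se L^2(H)$ be the subcomplex of elements all of whose bases are
Lorentzian planes. For a null vector $p$ put $M_p=R^2_p\cap M(H)$.
\end{dfn}

So $M_p$ corresponds to the elements of $L^1(H/p)$ with no base in
$p^\perp/p$. If $p$ is timelike, then $R^2_p\se M(H)$.

\begin{lem}\label{res}
The complexes $L^r(V)$, $M(H)$ and $M_p$ are resolutions of $\bigwedge^rV$,
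$\bigwedge^2H$ and $p\wedge H$, placed in degrees $r$, $2$ and $2$.
\end{lem}
\begin{proof}
Surjectivity of the augmentations is clear. Let $x$ be a cycle of the
augmented complex. In the top degree $x=0$. Otherwise take $w$ outside the
finitely many subspaces that occur in $x$. By \ref{hom},
$x-\pi x-\partial hx$ is an augmented cycle of $R^r_w$, hence a boundary by
induction on $r$. Also $\pi x$ is a boundary by induction on the dimension.
This settles $L^r(V)$.

In the other two cases we must keep all bases admissible. For $M_p$ work
in $H/p$ and take $w$ and $W$ in general position. For $M(H)$ take $w$
timelike and $W$ close to a general hyperplane through $w$. The projection
$(U_2+\R w)\cap W$ of a base $U_2$ is then close to a plane containing $w$,
so it is Lorentzian.
\end{proof}

For a linear form $f\neq 0$ and $r\ge2$, contraction with $f$ extends
uniquely to a map $i_f:L^r(V)\arr L^{r-1}(\ker f)$ which anticommutes with
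$\partial$, kills $L^r(\ker f)$ and takes $L^r[U]$ to
$L^{r-1}[U\cap\ker f]$. This follows from \ref{res} by induction on
$\dim U$. If $f(p)=1$, then $i_f(p\wedge x)$ is the projection of $x$ along
$p$. If $f(p)=0$, then $i_f$ anticommutes with multiplication by $p$.

Let $\St$ be the Steinberg module, with $\St(0)=\z$. For $V\ne0$ the
complex $\bigoplus_{U\se V}\St(V/U)$, graded by the codimension of $U$, is
exact by the Solomon--Tits theorem \cite[Chap. 3]{dup}. Hence, for a
complex $X$ graded by subspaces and $X(U)=\bigoplus_{U'\se U}X[U']$, the
sequence
\begin{equation}\label{stein}
\cdots\arr\bigoplus_{{\rm codim}\,U=i}X(U)\otimes\St(V/U)\arr\cdots
\arr X(V)\arr X[V]\arr0
\end{equation}
is exact.

\section{Prisms}

A \emph{relation} is a finite family of prisms whose sum is zero. The
relations that we need come from Cox's configuration \cite{cox}. In this
section a simplex $X$ also stands for its component in $L^1$.

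\begin{lem}\label{cox}
Let $\dim U=m\ge2$, $0\neq p\in U$, and let $X$ be a full-dimensional
simplex in $U/p$.
\par{\rm(i)} There is a relation $\sum_Sp_S\wedge X_S=0$ in $L^2[U]$,
indexed by the even subsets of $\{1,\dots,m\}$, such that the lines
$\R p_S$ are distinct and $p_\emptyset\wedge X_\emptyset=p\wedge X$.
\par{\rm(ii)} Let $U$ be Lorentzian and $p$ null. Call $X$ good if one can
take all $p_S$ null and $p_S\wedge X_S\in M_{p_S}$. Then the prisms over
good simplices span $M_p[U]$.
\end{lem}
\begin{proof}
(i) Let the facets of $X$ be parallel to the kernels of
$x_1,\dots,x_m\in(U/p)^\ast$, where $\sum_{i\geq 1} x_i=0$. Choose
$x_0\in U^\ast$ with $x_0(p)=1$ and a general skew matrix $(a_{ij})$. Put
$y_i=x_0+\sum_ja_{ij}x_j$. Then $\sum x_iy_i=0$, so $(x,y)$ embeds $U$ as a
maximal isotropic subspace of the split space $\R^{2m}$. Let $\Lambda_S$ be
the maximal isotropic subspace given by $y_i=0$ for $i\in S$ and $x_i=0$
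for $i\notin S$. The space $U\cap\Lambda_S$ is the kernel of the skew
matrix of size $|S|+1$ obtained by bordering $(a_{ij})_{i,j\in S}$ with
$\pm1$. So it is zero for $|S|$ odd and non-zero for $|S|$ even. Since
$\Lambda_S$ and $\Lambda_{S\triangle i}$ share $m-1$ equations, in the even
case it is a line $\R p_S$, and these lines are distinct.

The isotropic complements of $U$ form an affine space over $\bigwedge^2U$.
For $|T|$ odd let $\omega_T$ be the point given by $\Lambda_T$. For $|S|$
even and $S'=S\triangle\{i,j\}$, the difference
$\omega_{S\triangle i}-\omega_{S\triangle j}$ is a non-zero bivector in the
plane of $U$ cut out by the $m-2$ equations common to $\Lambda_S$ and
$\Lambda_{S'}$. This plane is $\lan p_S,p_{S'}\ran$. Thus
$(\omega_{S\triangle1},\dots,\omega_{S\triangle m})$ is a simplex $X_S$ in
a translate of $p_S\wedge U\simeq U/p_S$, and its facets are given by the
equations of $\Lambda_S$. The edge $ij$ of $X_S$ is the edge $ji$ of
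$X_{S'}$, and the flags of $U$ above these two edges are the same. So all
Hadwiger invariants of $\sum p_S\wedge X_S$ cancel in pairs. Finally
$X_\emptyset$ is homothetic to $X$, hence a multiple of it in $L^1$.

(ii) A quadratic form vanishing at $p$ can be written
$x_0\sum c_ix_i+\sum_{1\le i<j}b_{ij}x_ix_j$. If it is general, then so is
$a_{ij}=b_{ij}/(c_i-c_j)$. With this choice the form equals
$\sum c_ix_iy_i$, which vanishes at every $p_S$. If the form is Lorentzian,
then so are the bases $\lan p_S,p_{S'}\ran$. The Lorentzian forms vanishing
at $p$ are an open orbit of the stabilizer of $\R p$ in $GL(U)$. So for our
fixed form the good simplices contain a non-empty Zariski open set.

The stabilizer of $\R p$ in $O(U)$ is transitive on the flags of $U/p$
whose line is not in $p^\perp/p$. Hence a general simplex with any given
such flag is good. A convex polytope with no edge parallel to $p^\perp/p$
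is therefore a signed sum of good simplices: subdivide it barycentrically,
using general points in the affine hulls of its faces. These polytopes span
$M_p[U]$ by induction on $m$. Indeed, for $m\geq 3$ we have $x=h\partial x$
on $L^1[U/p]$, and for general $w,W$ the map $h$ takes such a polytope in a
hyperplane to a truncated prism of the same kind.
\end{proof}

\begin{thm}\label{gen}
{\rm(i)} For $r\ge2$, $L^r[V]$ is spanned by prisms.
\par{\rm(ii)} For $V$ Lorentzian, $M[V]$ is spanned by prisms along
timelike vectors.
\end{thm}
\begin{proof}
(i) The usual subdivision of a doubled simplex into two simplices and
products of lower dimensional simplices shows that $L^r$ is spanned by
products of $r$ elements of $L^1$. So we may assume $r=2$. We use induction
on $m=\dim V$, the case $m\le2$ being clear.

Write $V=\R w\oplus W$ and call a hyperplane transversal if it does not
contain $w$. Choose a generator $\bar p$ of each line in $W$ and put
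\[
\Phi=\bigoplus_{\bar p}\R[\R]\otimes_\R L^1[W/\bar p].
\]
To a prism $(\bar p+tw)\wedge X\in L^2[U]$, with $U$ transversal, attach
$[t]\otimes\pi X\in\Phi$. Let $C$ be spanned by the images of the relations
in transversal hyperplanes. By induction the transversal facets of
$y\in L^2[V]$ are sums of prisms,
$\partial_Uy=\sum_pp\wedge X_{U,p}$. They define an element
$c(y)\in\Phi/C$.

If $c(y)=0$, then $y$ is a sum of prisms. For we may then assume that each
$X_p=\sum_UX_{U,p}$ projects to zero along $w$. By \ref{hom}, applied in
$V/p$, the transversal facets of $hX_p$ are the $X_{U,p}$. So
$y+\sum p\wedge hX_p$ has no transversal facets, and by \ref{hom} it lies
in $R^2_w$.

A form $f\in W^\ast$ defines a shear $u_f$ of $V$ along $w$. It preserves
$C$ and multiplies the summand $\bar p$ by $[f(\bar p)]$. Take a relation
as in \ref{cox}(i) in a transversal hyperplane. For $S\ne\emptyset$ choose
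$f_S$ vanishing at $\bar p_S$ and with a prescribed value $s_S$ at
$\bar p_\emptyset$. Applying $\prod(u_{f_S}-1)$ to the relation we get
\begin{equation}\label{nil}
\prod_{S\ne\emptyset}([s_S]-1)\,[t]\otimes\pi X\in C.
\end{equation}
So $J^k\Phi\se C$, where $J$ is the augmentation ideal and $k=2^{m-2}-1$.
Moreover $c(y)$ is represented in $J\Phi$, because its augmentation is a
relation in $W$.

Let $\delta_\lambda$ multiply $w$ by $\lambda$ and fix $W$. As $\delta_2$
acts on $J^i/J^{i+1}$ by $2^i$, the operator $\prod_{0<i<k}(\delta_2-2^i)$
kills the quotient of $L^2[V]$ by the prisms. Apply this to the $m$
coordinate decompositions given by a basis of $V$. We get $m$ commuting
diagonalizable operators on the quotient, with eigenvalues at least $2$,
whose product is $4$. Since $m\ge3$, the quotient is zero.

(ii) Again use induction. Write $y\in M[V]$ as a sum of prisms by (i).
Choose a timelike $w$ orthogonal to none of their directions, and let
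$W=w^\perp$. For large $\lambda$ the element $\delta_\lambda y$ is then a
sum of timelike prisms.

Define $\Phi$, $C$ and $c$ as before, using only timelike directions. As
before the kernel of $c$ consists of sums of timelike prisms. If $p$ is
timelike in \ref{cox}(i), stretching $U$ along $p$ makes all $p_S$ timelike.
They remain so after applying $\delta_\lambda$, $\lambda\ge1$, and then
shears which are small independently of $\lambda$. So by \eqref{nil} the
$k$-th difference of $\lambda\mapsto c(\delta_\lambda y)$, with a small
step $s>0$, vanishes on $[1,\infty)$. The $k$-th difference with step $ls$,
$l$ a positive integer, is a sum of forward shifts of it and vanishes too.
Taking $l$ large, we express $y$, modulo timelike prisms, through the
$\delta_\lambda y$ with $\lambda$ large.
\end{proof}

\section{The complex of a light cone}

Let $H$ be Lorentzian of dimension $d$, $Q$ its sphere of null lines, $G$
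its group of isometries preserving each half of the light cone, and $G^0$
the kernel of $\det$ on $G$. Let $I(H)$ and $Z(H)$ be the image and the
kernel of the sum map
\[
\Pi(H):=\bigoplus_{p\in Q}M_p\arr M(H).
\]
Put $N(H)=M(H)/I(H)$ and place $N[U]$ in degree $\dim U-2$. Note that
$N[U]=0$ if $\dim U=2$.

\begin{thm}\label{triv}
The group $G^0$ acts trivially on the homology of $N(H)$.
\end{thm}
\begin{proof}
We may assume $d\ge3$. By \ref{res} the homology groups in question are
\[
\hh=\ker\bigl(H_j(I)\arr H_j(M)\bigr),\qquad2\le j<d.
\]
Represent $z\in\hh$ by $x\in\Pi_j$ whose sum $\bar x$ is a boundary in $M$.
By \ref{cox}(ii), $x$ is the sum of the $\emptyset$-terms of finitely many
relations $c_i\in Z[U_i]$, $\dim U_i=j$. Call $w\in Q$ \emph{general} if it
lies in no $U_i$.

For $w\in Q$, with a chosen generator, the unipotent radical of its
stabilizer is $A=w^\perp/w$. It acts simply transitively on
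$Q\setminus w$. We identify these two sets by choosing an origin $w'$. Let
$\Pi^w\se\Pi$ be the part supported on subspaces not containing $w$. For
$p\ne w$, contraction with $\lan w,\cdot\,\ran$ maps $p\wedge H\simeq H/p$
onto $A$, with kernel spanned by $w$. This gives an $A$-equivariant map
\[
\rho:\Pi^w\arr\R[A]\otimes_\R L^1(A),
\]
where the first factor records the point $p$. It commutes with $\partial$
up to sign. The dilation by $t>0$, which multiplies $w$ by $t$ and $w'$ by
$t^{-1}$, acts on the target by
\begin{equation}\label{dil}
[a]\otimes X\mapsto t^{-1}[ta]\otimes X.
\end{equation}

\emph{Step 1. If $x\in\Pi^w$ and $\rho x=0$, then $z=0$.}
Write $x=(p\wedge X_p)$. Each $X_p$ projects to zero along $w$. Apply
\ref{hom} in $H/p$ with a general complement to $w$. It shows that $\bar x$
is homologous in $I$ to a cycle supported on subspaces containing $w$. By
\ref{hom}, applied in $H$, this cycle lies in $R^2_w\cap M=M_w$. It has
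zero augmentation, so it bounds in $M_w$ by \ref{res}.

Thus for $x\in\Pi^w$ the class $z$ depends only on $\rho x$. It vanishes if
$\rho x$ lies in the $\R[A]$-submodule $C=\rho(Z\cap\Pi^w)$.

\emph{Step 2. For general $w$,
\begin{equation}\label{ann}
\prod_k([s_kb_k]-1)\,z=0\qquad\text{for all }s_k>0,
\end{equation}
where $b_k\in A\setminus0$ runs over the differences $p_S-p_\emptyset$
of points of the relations $c_i$.}
Write $\rho c_i=\sum_S[a_S]\otimes X_S$. By \eqref{dil}, $C$ contains
$c(t)=\sum_S[ta_S]\otimes X_S$ for all $t>0$. The operation
$c(t)\mapsto c(t+s)-[sa_S]c(t)$ removes the term $S$, and it multiplies the
term $T$ by $[sa_T]-[sa_S]$. Removing all terms with $S\ne\emptyset$ and
putting $t=1$, we find that
$\prod_S([s_S(a_S-a_\emptyset)]-1)$ multiplies
$[a_\emptyset]\otimes X_\emptyset$ into $C$. Now take the product over $i$.

\emph{Step 3. For every $w_0\in Q$ and $a\in A_0=w_0^\perp/w_0$, some power
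of $[a]-1$ kills $z$.}
Otherwise there is a prime ideal $\mathfrak p$ of $\R[A_0]$ which contains
the annihilator of $z$ but not $[a]-1$. The vectors $b$ with
$[sb]-1\in\mathfrak p$ for all real $s$ form a proper subspace
$Y\subset A_0$. Put
\[
\Sigma=\{g\in G^0: gz\ne0\text{ in }\hh_{\mathfrak p}\}.
\]
This set contains $1$. The difference of two points $p,p'$ of
$Q\setminus w_0$ is proportional to the contraction of $p\wedge p'$ with
$w_0$. So for $g$ in a non-empty Zariski open set, $w_0$ is general for
$gx$ and none of the vectors $b_k$ attached to $gx$ lies in $Y$. By Step 2
such a $g$ is not in $\Sigma$. Hence the Zariski closure $\overline\Sigma$
is a proper subvariety of $SO(H)$. Let $\Sigma_0$ be one of its irreducible
components.

Let $w$ be general for $x$ and let $g\in\Sigma$. Expand \eqref{ann} and
apply $g$. We see that for each positive $(s_k)$ there is a non-empty set
$T$ of indices with $g\cdot[\sum_{k\in T}s_kb_k]\in\Sigma$. By Zariski
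density, for a single $T$ these elements lie in $\overline\Sigma$ for all
real $(s_k)$. So $g\cdot[\R b_k]\se\overline\Sigma$ for some $k$. For fixed
$k$ this is a closed condition on $g$, so one $k$ works on all of
$\Sigma_0$. As $\Sigma_0\cdot[\R b_k]$ is irreducible, it equals
$\Sigma_0$.

Thus, for every general $w$, the Lie algebra of the right stabilizer of
$\Sigma_0$ contains a non-zero element $w\wedge b$ with $b\perp w$. Its
square sends $v$ to a non-zero multiple of $\lan v,w\ran w$. So this Lie
algebra acts irreducibly on $H$. A connected Lie subgroup of $G^0$ acting
irreducibly on $H$ is $G^0$ itself \cite[Thm. 1.1]{d-o}. This contradicts
$\Sigma_0\ne SO(H)$.

\emph{Step 4. Weights.}
Take $w$ and $w'$ general and let $\delta$ be the dilation by $2$. The
augmentation of $\rho x$ is the image of $i_{\lan w,\cdot\ran}\bar x$ in
$L^1(A)$, so it is a boundary $\partial X'$. Lift $X'$ to a general
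complement of $w$ in some $H/p$, and change $x$ by the boundary of the
resulting prism. We may then assume that $\rho x$ has augmentation zero.

Choose a finitely generated subgroup $\Gamma\se A$ and a finite dimensional
$E\se L^1(A)$ with $\rho x\in\Phi:=\R[\Gamma]\otimes_\R E$. Let $J$ be the
augmentation ideal of the noetherian ring $\R[\Gamma]$. Let $\Phi'\se\Phi$
be the submodule generated by the $\delta^i\rho x$, $i\ge0$. By Step 1 it
maps to $\hh$. It is finitely generated, so by Step 3, which holds for all
classes, the map kills $J^k\Phi'$ for some $k$. By the Artin--Rees lemma it
kills $J^l\Phi\cap\Phi'$ for some $l\geq 2$. Now $\rho x\in J\Phi$, and by
\eqref{dil} $\delta$ acts on $J^{i+1}\Phi/J^{i+2}\Phi$ by $2^i$. Therefore
\[
\prod_{i=0}^{l-2}(\delta-2^i)\,z=0.
\]
Interchanging $w$ and $w'$ gives an equation of the same form for
$\delta^{-1}$. Together they imply $\delta z=z$. Quotients of two such
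dilations with the same $w$ fill an open subset of $A$. So $z$ is fixed by
two opposite unipotent radicals, and these generate $G^0$.
\end{proof}

Next we determine the action of $G/G^0$. Coefficients are real.

\begin{lem}\label{det}
The group $H_i(O(k),\det)$ vanishes if $k$ is odd or if $i<k/2$. If $d$ is
even, then $H_i(G,\det)=0$ for $i<d/2$.
\end{lem}
\begin{proof}
For odd $k$ the central element $-1$ acts by $-1$. For the same reason
$H_\ast(O(c),\St\otimes\det)=0$ for odd $c$. Consider the exact complex
$\bigoplus_U\St(\R^k/U)$. By Shapiro's lemma and induction on $k$, the
terms of even codimension $c\ge2$ contribute to $H_i(O(k),\det)$ only for
$i\ge c-1+(k-c)/2\ge k/2$.

For $G$, resolve $\R$ by the polyhedral chains of hyperbolic space. The
chains spanning a subspace of $H$ of dimension $u$ have degree $u-1$, and
their homology has the factor $H_\ast(O(d-u),\det)$. So $u$ is even, and
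the total degree is at least $u-1+(d-u)/2\ge d/2$.
\end{proof}

\begin{prp}\label{char}
If $d$ is odd, then $N(H)$ is acyclic. If $d$ is even, then $G$ acts on its
homology through $\det$.
\end{prp}
\begin{proof}
We prove this by induction on $d$, together with the vanishing of the
hyperhomology $H_i(G,N(H))$ for $i<d$. The case $d=2$ is trivial.

By \ref{gen}(ii), $N[H]$ is spanned by the elements $p\wedge X$ with $p$
timelike and $X\in L^1[p^\perp]$. Every Euclidean simplex is a signed sum
of polytopes with a mirror symmetry \cite[Chap. 2]{dup}, and a reflection
reverses their orientation. Hence $H_0(G,N[H])=0$. If $d$ is odd, then $-1$
on $p^\perp$ has determinant $1$ and acts on $X$ by $-1$. So in this case
$H_0(G,N[H]\otimes\det)=0$ as well.

Apply \eqref{stein} to $N$. By induction a proper subspace $U$, of
dimension $u$, contributes to $H_i(G,N(H))$ only for $i\ge u+(d-u-1)$.
Therefore
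\begin{equation}\label{van}
H_i(G,N(H))=0\qquad\text{for }i\le d-2.
\end{equation}
Filtering $N(H)$ by degree gives a spectral sequence for
$H_\ast(G,N(H)\otimes\det)$. Its terms are
\[
H_\ast(G_U,N[U]\otimes\det)\otimes_\R H_\ast(O(d-u),\det),
\]
shifted by $u-2$, where $G_U$ is the Lorentz group of $U$. Only
$u\equiv d\bmod2$ and $u\ge3$ occur. If $d$ is even, these terms vanish in
total degree $<d/2$ by \ref{det}. If $d$ is odd, the first factor vanishes
for all odd $u<d$; this follows successively from the same spectral
sequence for the acyclic complexes $N(U)$. So for odd $d$ the abutment
vanishes in degrees $\le d-2$.

By \ref{triv} each $H_j(N(H))$ is a sum of trivial characters and
determinant characters. The lowest non-zero one has $j\le d-2$ and equals
$H_j(G,N(H))\oplus H_j(G,N(H)\otimes\det)$. So for odd $d$ there is none,
and for even $d$ it has $j\ge d/2$.

Let $d$ be even. By \ref{det} the determinant characters contribute to the
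spectral sequence $H_i(G,H_j(N(H)))$ only in total degree $\ge d$. A
trivial character of lowest degree would therefore survive, contrary to
\eqref{van}. So there is none, and $H_i(G,N(H))=0$ for $i<d$.
\end{proof}

\section{Cancellation theorem}

Let $V$ be Euclidean. For $U\se V$ let $Z'(U)$ be the kernel of the sum map
$\bigoplus_pR^2_p\arr L^2(U)$, where $p$ runs over the lines of $U$. Put
$\tilde U=U\perp\R e$ with $\lan e,e\ran=-1$, and let $\pi:\tilde U\arr U$
be the projection. It maps $Z(\tilde U)$ to $Z'(U)$.

\begin{prp}\label{sph}
The space $Z'[V]$ is spanned by the spaces $\pi Z[H]$, where $H$ runs over
the Lorentzian hyperplanes of $\tilde V$ not containing $e$.
\end{prp}
\begin{proof}
Let $\iota$ act by $-1$ on $V$ and fix $e$. By \ref{char},
$N(\tilde U)^\iota$ is acyclic for all $U\ne0$. So by \ref{res} the complex
$Z(\tilde U)^\iota$ has homology only in degree $2$, equal to the
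$\iota$-invariants in the kernel of
$\bigoplus_{\hat p\ {\rm null}}\hat p\wedge\tilde U\arr\bigwedge^2\tilde U$.
By \ref{res} and \ref{gen}, $H_2(Z'(U))$ is the kernel of
$\bigoplus_pp\wedge U\arr\bigwedge^2U$. For $|p|=1$ and $a\perp p$ the
formula
\[
p\wedge a\mapsto\tfrac12\bigl((p+e)\wedge a,\ (p-e)\wedge a\bigr)
\]
defines a section of $\pi$ on these homology groups, compatible with
inclusions of subspaces.

By induction on $\dim U$ it lifts to maps $s:Z'[U]\arr Z(\tilde U)^\iota$
which preserve the degree and commute with $\partial$. We have $\pi s=1$:
for planes because then $Z'[U]=H_2(Z'(U))$, and in general by induction
because $\partial$ is injective on $Z'[U]$. Now $sZ'[V]$ is supported on
hyperplanes of $\tilde V$, and $\pi$ kills the components whose hyperplane
contains $e$.
\end{proof}

Put $\pp^r(n)=H_0(O(n),L^r[\R^n]\otimes\det)$. Then
$\bigoplus_r\pp^r(n)$ is the scissors congruence group of $\R^n$, and
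$\E_n(\R)=\bigoplus_r\pp^r(2n-1)$ \cite[Chap. 2]{dup}. The action of $-1$
shows that $\pp^r(n)=0$ unless $n-r$ is even. Let $\sigma$ be the
orthogonal product with the unit interval.

\begin{thm}\label{can}
The map $\sigma:\pp^r(n)\arr\pp^{r+1}(n+1)$ is bijective for all
$r,n\ge1$.
\end{thm}
\begin{proof}
It is surjective by \ref{gen}(i). Let $\phi$ be a linear form on
$\pp^r(n)$ and let $V=\R^{n+1}$. For a unit vector $p$ and
$X\in L^r[p^\perp]$ put $\phi_p(p\wedge X)=\phi(X)$, with $p^\perp$
oriented by $p$. It is enough to show that the $\phi_p$ are restrictions of
one linear form on $L^{r+1}[V]$. Since prisms span, that form will factor
through $\pp^{r+1}(n+1)$ and extend $\phi$.

Let $r=1$. We must show that $\sum\phi_p$ kills $Z'[V]$. We use a variant
of Sah's circumcenter argument \cite{sah2}. By \ref{sph} we may take a
relation $(p\wedge X_p)$ which comes from a hyperplane
$\{x+\lan x,v\ran e\}$. Its directions lie on the sphere $|p|=1$,
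$\lan p,v\ran=1$. Each base $U_2$ of a term contains exactly two points
$p,p'$ of this sphere.

The vector $v-p\in p^\perp$ is not orthogonal to $p'$. So it has a non-zero
projection to every subspace $W\se p^\perp$ in a flag of $X_p$. If
$\dim W\ge2$, Lemma \ref{hom} for this projection and its orthogonal
complement in $W$ gives $1=h\partial$ on $L^1[W]$. Iterating, we express
$X_p$ through its Hadwiger invariants. Thus
\[
\phi_p(p\wedge X_p)=\sum_{\mathcal F}T(p,\mathcal F,v)(\omega_{p,\mathcal F}).
\]
Here $\omega_{p,\mathcal F}\in\bigwedge^2U_2$ is the Hadwiger invariant of
$p\wedge X_p$ along $\mathcal F=(U_2\subset U_3\subset\cdots)$, and the
linear forms $T$ satisfy
\[
T(gp,g\mathcal F,gv)(g\omega)=\det(g)\,T(p,\mathcal F,v)(\omega),
\qquad g\in O(V).
\]
The reflection interchanging $p$ and $p'$ fixes $v$ and $\mathcal F$, and
it acts on $\bigwedge^2U_2$ by $-1$. Hence
$T(p,\mathcal F,v)=T(p',\mathcal F,v)$. Since
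$\omega_{p,\mathcal F}+\omega_{p',\mathcal F}=0$, we get
$\sum\phi_p(p\wedge X_p)=0$.

Let $r\ge2$ and assume the theorem for $r-1$. Fix a unit vector
$v\in\R^n$. By \ref{hom}, contraction with $v$ and the facet maps give an
isomorphism
\[
L^r[\R^n]\simeq L^{r-1}[v^\perp]\oplus\bigoplus_UL^r[U],
\]
where $U$ runs over the hyperplanes with $v\notin U\ne v^\perp$. The
$O(v^\perp)$-orbit of $U$ is determined by an angle $\vartheta$. So
$\mathcal Q^r(n):=H_0(O(v^\perp),L^r[\R^n]\otimes\det)$ satisfies
\[
\mathcal Q^r(n)\simeq\pp^{r-1}(n-1)\oplus
\bigoplus_{0<\vartheta<\pi/2}\mathcal Q^r(n-1),
\]
compatibly with $\sigma$ up to sign. By induction on $n$, the map
$\sigma:\mathcal Q^r(n)\arr\mathcal Q^{r+1}(n+1)$ is injective. Hence there
is a linear form $\Psi$ on $L^{r+1}[V]$ which restricts to $\phi_p$ for
every $p\perp v$.

For arbitrary $p$, the space $R^{r+1}_p[V]$ is spanned by double prisms
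$y=p\wedge p'\wedge X$, by \ref{gen}(i). Such a $y$ is a prism along every
line in the plane $\lan p,p'\ran$. Rotating this plane shows that
$\phi_{p_0}(y)$ is the same for all unit vectors $p_0$ in it. One of them
is orthogonal to $v$, so $\phi_p(y)=\Psi(y)$.
\end{proof}

\section{The spectral sequence}

In this section $K$ is a Pythagorean subfield of $\R$, so that every
subspace of $K^n$ has an orthonormal basis. Put $X=K^\infty$,
$O=\bigcup_nO(n,K)$ and $\Omega^i=\Omega^i_K$. Orthogonal sum makes
$\mm=\bigoplus_{s,j}H_s(O,\bigwedge^j_KX)$ an algebra. The following
computation is of the kind made by Djament \cite{dja}. We include a proof.

\begin{lem}\label{stab}
The algebra $\mm$ is free graded commutative over $H_\ast(O,K)$ on the
spaces $\Omega^s$, $s$ odd, placed in bidegree $(s,2)$. Up to a non-zero
rational factor, the isomorphism $H_1(O,\bigwedge^2_KX)\simeq\Omega^1$ is
the pairing with the cocycle $g^{-1}dg$.
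\end{lem}
\begin{proof}
Let $A$ be a finite dimensional $\q$-vector space. The Gram map identifies
the $O$-orbits in $X\otimes_\q A$ with the monoid $C(A)$ of sums of squares
in $K\otimes S^2A$. The inclusion of each stabilizer in $O$ is a homology
isomorphism, because on each $O(n)$ a shift of coordinates is conjugate to
the identity. So $EO\times_O(X\otimes_\q A)\arr BO\times C(A)$ is a
homology isomorphism.

Apply this in each degree to the bar construction $A_\bullet$ of $A$. A
connected simplicial commutative monoid has the homology of its group
completion \cite{qui}. The group completion of $C(A_\bullet)$ is
$K\otimes S^2A_\bullet$. Its only homotopy group is
$\pi_2=K\otimes\bigwedge^2A$, and its fundamental class pulls back to the
$2$-cocycle given by the scalar product. Take $A=\q^j$ and the part of
rational homology on which $(\q^\ast)^j$ acts multilinearly. We find that
the map to a trivial module
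\[
X^{\otimes_\q j}\arr\bigoplus_{\text{matchings of }\{1,\dots,j\}}
K^{\otimes_\q j/2},
\]
given by scalar products of matched factors, induces an isomorphism on
$H_\ast(O,-)$.

This map is $K^{\otimes j}$-linear and its source is free. Take the derived
tensor product with $K$ over $K^{\otimes j}$. Since
${\rm Tor}^{K\otimes K}_\ast(K,K)=\Omega^\ast$, we obtain
\[
H_\ast(O,X^{\otimes_Kj})\simeq H_\ast(O,\q)\otimes
\bigoplus_{\text{matchings}}(\Omega^\ast)^{\otimes_Kj/2}.
\]
Products correspond to juxtaposition of matchings, and interchanging two
matched factors acts on $\Omega^s$ by $(-1)^s$. Taking alternating parts
gives the first claim. For $j=2$, $s=1$, the isomorphism comes from the
connecting map of the extension of $X\otimes_KX$ given by
$X\otimes_\q X$ modulo the square of the diagonal ideal. The cocycle of
this extension is $g^{-1}dg$.
\end{proof}

Define $\pp^r(n)$ over $K$ as in section 5, and let
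$\pp_k=\colim_r\pp^r(r+2k)$ along $\sigma$. Choose a basis $\omega_\alpha$
of $\Omega^1$ and elements $t_\alpha\in K\otimes S_1(K)$ with
$d\theta(t_\alpha)=\omega_\alpha$.

\begin{thm}\label{ss}
The Dehn invariant induces isomorphisms $\pp_k\simeq B_k(K)$, and
$K\otimes S(K)$ is the polynomial ring $B(K)[t_\alpha]$.
\end{thm}
\begin{proof}
Let $V=K^{r+m}$. By \eqref{stein} and \ref{res}, $L^r[V]\otimes\det$ has a
right resolution whose $j$-th term, $0\le j\le m$, is
\[
\bigoplus_{\dim U=r+j}\bigwedge\nolimits^r_KU\otimes\St(V/U)\otimes
\det\nolimits_V\simeq
\bigoplus_{\dim U=r+j}\bigwedge\nolimits^j_KU\otimes\St(U^\perp)\otimes
\det\nolimits_{U^\perp}.
\]
Together with the same complexes for $r=0$, these are multiplicative under
orthogonal sums. Take hyperhomology of $O(V)$ and pass to the limit along
$\sigma$. By Shapiro's lemma we get a multiplicative spectral sequence,
graded by $m$, with
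\[
E_1=\mathcal S\otimes\mm,\qquad
\mathcal S=\bigoplus_lH_\ast(O(l),\St(K^l)\otimes\det)\otimes\q.
\]
A class of homological degree $s$ in column $j$ has total degree $s-j$. The
abutment in total degree $0$ is $\bigoplus_k\pp_k$.

The part of $\mathcal S$ with $s=0$ is $S(K)$, by the presentation of the
Steinberg module in \cite{l-s}. The edge map $\pp_k\arr K\otimes S_k(K)$ is
$D$. The action of $-1$ kills the terms with $l$ or $j$ odd, so $E_2=E_1$.
The differential $d_2$ is a $K$-linear derivation which vanishes on $\mm$.
For $V=K^2$ and $r=0$ it sends an angle to the corresponding rotation in
$H_1(O(2),\det)$. So by \ref{stab}, after normalization, $d_2=d\theta$ on
$K\otimes S_1$.

By \ref{stab}, $\mm=\bigwedge_K\Omega^1\otimes_K\mm'$, where $\mm'$ is the
sum of $K$ and terms of positive total degree. Let $i_\alpha$ be the odd
derivation of $E_2$ which kills $\mathcal S$ and $\mm'$ and has
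$i_\alpha\omega_\beta=\delta_{\alpha\beta}$. Put
$\partial_\alpha=[d_2,i_\alpha]$. This derivation kills $\mm$ and takes
$\mathcal S$ into the column $j=0$. So it commutes with every $i_\beta$,
and hence with every $\partial_\beta$. It lowers $m$, and
$\partial_\alpha t_\beta=\delta_{\alpha\beta}$. Each element is killed by
almost all of these operators. By Taylor's formula,
\[
E_2=E'\otimes_KK[t_\alpha]\otimes_K\bigwedge\nolimits_K\Omega^1,
\]
where the subcomplex $E'$ is the common kernel of all $i_\alpha$ and
$\partial_\alpha$. The last two factors form a polynomial de Rham complex,
so $E_3=H(E')$.

Now $E'\se\mathcal S\otimes\mm'$. Thus $E'$ is zero in negative total
degree, and in total degree $0$ it is a subring $B'$ of $K\otimes S(K)$,
lying in the column $j=0$. It follows that $D$ maps $\bigoplus\pp_k$
isomorphically onto $B'$, and that $K\otimes S(K)=B'[t_\alpha]$.

As the image of $D$, the ring $B'$ is a subcomodule, and
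$B'_1=\ker d\theta$. Therefore $\nabla B'=0$. Since
$\nabla t_\alpha=\omega_\alpha$, we get
$\nabla=\sum\omega_\alpha\,\partial/\partial t_\alpha$ and $B'=B(K)$.
\end{proof}

\begin{prp}\label{real}
The map $D:\E_n(K)\arr\bigoplus_{k<n}B_k(K)$ is surjective. It is bijective
for $K=\R$.
\end{prp}
\begin{proof}
We have $\E_n(K)=\bigoplus_{k<n}\pp^{2n-1-2k}(2n-1)$. The maps $\sigma$ are
surjective by \ref{gen}(i), and for $K=\R$ they are bijective by
\ref{can}. Now apply \ref{ss}.
\end{proof}

\section{Algebraically closed fields}

Until Theorem \ref{final}, $F$ is algebraically closed of uncountable
transcendence degree over $\q$. For a countable subfield $C$ let $\rr_C$ be
the poset of Pythagorean closures in $F$ of the fields $\q(T)$, where $T$
is a finite or countable set algebraically independent over $C$. Put
$\rr=\rr_\q$. Every $K\in\rr$ embeds in $\R$, so section 6 applies to it.
Note that these posets are not directed.

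\begin{lem}\label{cover}
The natural maps $\colim_{K\in\rr_C}\E_n(K)\arr\E_n(F)$ and
$\colim_{K\in\rr_C}S_k(K)\arr S_k(F)$ are bijective.
\end{lem}
\begin{proof}
Call a simplex generic if its squared edge lengths are algebraically
independent over $C$. An isometry puts it in triangular form, uniquely up
to the signs of the axes. Its non-zero coordinates are then algebraically
independent over $C$. So a generic simplex defines a class in the colimit,
taken with the sign of the isometry. If it is isometric to a simplex over
some $K\in\rr_C$, then its triangular form is defined over $K$, and the two
classes agree.

Let $\tau$ be a non-flat Euclidean simplex over $F$, of dimension $d=2n-1$.
In the affine hull $A$ of each face choose a point $b_A$. Take these points
independent and generic over $C$ and the coordinates of $\tau$. The
barycentric subdivision with vertices $b_A$ consists of generic simplices.
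Let $\Phi(\tau)$ be its class in the colimit.

Replace one point $b_A$ by a new generic point $b_A'$, where $\dim A=j$.
For each flag through $A$, the points
$b_0,\dots,b_{j-1},b_j,b_j',b_{j+1},\dots,b_d$ are defined over a member of
$\rr_C$, once the flag is moved to the coordinate flag. So their boundary
relation holds in the colimit. The terms omitting $b_i$, $i>j$, are flat.
A term omitting $b_i$, $i<j$, is generic, and it cancels against the term
from the other flag which differs in position $i$. Hence $\Phi(\tau)$ does
not depend on the choices.

Put $\Phi=0$ on flat simplices. In the boundary of a Euclidean
$(d+2)$-tuple, the signed flags of affine hulls cancel. Choosing $b_A$ to
depend only on $A$, we see that $\Phi$ is defined on $\E_n(F)$.

A simplex equals its subdivision in $\E_n(F)$, by successive stellar
subdivisions. The tuples which occur are Euclidean, because each new face
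specializes to an old face of the same dimension. If $\tau$ is defined over
$K\in\rr_C$, the same argument works over the Pythagorean closure of a
purely transcendental extension of $K$. So $\Phi$ is inverse to the natural
map. For $S_k$ replace hyperplanes by their normals, affine hulls by linear
spans, and edge lengths by the Gram matrix.
\end{proof}

Put $\B_k=\colim_{K\in\rr}B_k(K)$ and $\B=\bigoplus_k\B_k$.

\begin{lem}\label{ring}
We have $\E_n(F)\simeq\bigoplus_{k<n}\B_k$. The group $\B$ is a commutative
$F$-algebra, and the maps $B(K)\arr\B$ and $D:\B\arr F\otimes S(F)$ are
ring homomorphisms.
\end{lem}
\begin{proof}
Embed $K\in\rr$ in $\R$. By \ref{real}, an element of $\E_n(K)$ killed by
$D$ vanishes in $\E_n(\R)$. The relations which show this are defined over
a countable extension of $K$, and that field embeds in $F$ over $K$. So the
element vanishes in $\E_n(F)$. With \ref{real} and \ref{cover} this proves
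the first claim. It also shows that $\B=\colim_{K\in\rr_C}B(K)$ for every
countable $C$.

If $K\in\rr$ and $K'\in\rr_K$, then $K$ and $K'$ lie in a common member of
$\rr$. So $B(K)$ acts on $\colim_{K'\in\rr_K}B(K')=\B$, compatibly with
inclusions of $K$. This defines the product. It is commutative and
associative, as one checks on elements of independent fields. It extends
the product of $B(K)$: by the subdivision in \ref{cover}, an element of
$B(K)$ becomes, in a single larger member of $\rr$, a sum of elements from
members of $\rr_K$. Finally $\B_0=\E_1(F)=F$.
\end{proof}

Let $e:B_1(K)\arr\B_1$ be the natural map. For $a\in K$ let
$\xi_a\in K\otimes S_1(K)$ be $1+a^2$ times the angle from slope $0$ to
slope $a$, so that $d\theta(\xi_a)=da$. The next proof is a generic version
of Jessen's cocycle argument \cite{jes}.

\begin{lem}\label{cocy}
There are a function $f$ from the transcendental elements of $F$ to $\B_1$
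and $K$-linear maps $r_K:K\otimes S_1(K)\arr\B_1$, $K\in\rr$, which extend
$e$ and satisfy $r_K(\xi_a)=f(a)$ for all transcendental $a\in K$.
\end{lem}
\begin{proof}
Say that an identity holds generically if it holds for algebraically
independent arguments. In a field of infinite transcendence degree, the
tuples $(g_0,\dots,g_i)$ with $g_1-g_0,\dots,g_i-g_0$ algebraically
independent span a free resolution of $\z$ over the additive group. Indeed,
any cycle can be coned off with a new variable. So generic cochains compute
its cohomology. In particular a generically additive function extends to an
additive one, and a generic symmetric $2$-cocycle with values in a
$\q$-vector space is a coboundary. The same holds for independence over a
finitely generated subfield.

For each $K$ choose a linear extension $r'$ of $e$, and put
$g(a)=r'(\xi_a)$. The expressions
\[
g(a)+g(b)-g(a+b),\qquad g(ab)-ag(b)-bg(a)
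\]
are values of $e$. So they do not depend on $K$ or $r'$, and they are
defined for all algebraically independent $a,b\in F$. Any independent
triple lies in some $K$. Hence the first expression is a generic symmetric
cocycle, and there is an $f$ such that each $g-f$ is generically additive.

The second expression, formed with $g-f$, is then generically bi-additive.
Extending in one variable at a time gives a $\q$-bilinear symmetric
Hochschild $2$-cocycle of $F$ with values in $\B_1$. Since $F$ is formally
smooth over $\q$, it is the coboundary of an additive map. Correct $f$ by
that map. Then each $g-f$ also satisfies the Leibniz rule generically.

If $K$ has infinite transcendence degree, then $g-f$ is therefore the
restriction of a derivation, given by a linear map
$\lambda:\Omega^1_K\arr\B_1$. Put $r_K=r'-\lambda\circ d\theta$. For other
$K$, restrict from a larger field.
\end{proof}

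\begin{thm}\label{final}
Let $F$ be $\R$ or an algebraically closed field of characteristic zero.
Then \eqref{main} is exact for all $n\ge1$, and there are canonical
isomorphisms
\[
H^i(\E^\ast_{(n)}(F))\simeq\Omega^{i-1}_{F/\q},\qquad1\le i\le n,
\]
under which the homothety $\lambda$ acts by $\lambda^{2(n-i)+1}$.
\end{thm}
\begin{proof}
First let $F$ be algebraically closed of uncountable transcendence degree.
By \ref{ss} there is a unique ring homomorphism $K\otimes S(K)\arr\B$ which
extends $B(K)\arr\B$ and $r_K$. The ring $K\otimes S(K)$ is generated by
$B(K)$ and the $\xi_a$ with $a$ transcendental, so these homomorphisms are
compatible with inclusions. By \ref{cover} they define an $F$-linear map
$r:F\otimes S(F)\arr\B$, and $rD=1$. So $D:\B\arr F\otimes S(F)$ is
injective.

By \ref{cocy} the function $a\mapsto\xi_a-Df(a)\in F\otimes S_1(F)$ is
generically a derivation. It therefore gives a linear section
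$s:\Omega^1_F\arr F\otimes S_1(F)$ of $d\theta$. Put
$t_\alpha=s(\omega_\alpha)$ for a basis $\omega_\alpha$ of $\Omega^1_F$. By
\ref{cover} the algebra $F\otimes S(F)$ is generated by $D\B$ and the
$\xi_a$, hence by $D\B$ and the $t_\alpha$. The derivation $\nabla$ kills
$D\B$ and sends $t_\alpha$ to $\omega_\alpha$. Differentiating a relation
of least degree shows that the $t_\alpha$ are algebraically independent
over $D\B$. Hence $D\B=B(F)$. With \ref{ring} we have proved
\[
\E_n(F)\simeq\bigoplus_{k<n}B_k(F),\qquad F\otimes S(F)=B(F)[t_\alpha].
\]
For $F=\R$ the same holds by \ref{ss} and \ref{real}. In both cases
$(\Omega^\ast\otimes S,\nabla)$ is the de Rham complex of $B(F)[t_\alpha]$
over $B(F)$, so it is a resolution of $B(F)$. Taking its parts of weight
less than $n$ gives the exactness of \eqref{main}.

An arbitrary algebraically closed $F$ of characteristic zero lies in a
field $F'$ of the kind just treated. Finitely many generators and relations
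over $F'$ are defined over a finitely generated $F$-algebra, in which we
may invert the relevant non-zero determinants. This algebra retracts onto
$F$ by the Nullstellensatz. So the terms of \eqref{main} for $F$ inject
into those for $F'$, and an element which bounds over $F'$ bounds over $F$.
Thus \eqref{main} is exact for $F$.

The sum of the sequences \eqref{main} over all $n$ is a resolution of the
comodule $\bigoplus_n\E_n(F)$ by cofree comodules. The primitive part of
its $j$-th term has one copy of $\Omega^j$ in each weight $n>j$, and
$\nabla$ vanishes on the primitives. So the cobar cohomology in weight $n$
and degree $j+1$ is $\Omega^j$. This copy belongs to the resolution of the
summand $B_j(F)$ of $\E_n(F)$, which records the volumes of the faces of
dimension $2(n-j)-1$. This gives the action of the homotheties.
\end{proof}

\begin{rem}
\par(i) The action of $F^\ast$ found here is the twist $\lan n-i\ran$ of
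\cite[Sec. 2]{gon2}. In the statement of \cite[Conj. 1.1]{gon2} in the
arXiv version the twist is printed as $\lan n\ran$.
\par(ii) For $F=\R$ and $i=1$ the theorem says that volume and Dehn
invariants separate the scissors congruence classes of $\R^{2n-1}$. By
\ref{can} and \ref{ss} the same holds in even dimensions.
\end{rem}

\end{document}
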